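\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\bv}{{\mathbf v}}
\newcommand{\bw}{{\mathbf w}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Leb}{\operatorname{Leb}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}{Remark}

\begin{document}
\title[The Square Fibonacci Hamiltonian]{The Square Fibonacci Hamiltonian: Characterization of Cantor Spectrum\\ and Sums of Cantor Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spectrum of the square Fibonacci Hamiltonian is the sum of two Cantor sets. For every pair of positive coupling constants, we prove that it is the closure of its interior if the Hausdorff dimensions of the two sets add up to more than one, and a Cantor set of Lebesgue measure zero otherwise. The main step is a theorem that produces intervals in sums of dynamically defined Cantor sets at the sharp dimension threshold, under an explicit nonlinearity condition and without perturbing the sets.
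\end{abstract}

\maketitle

\section{Introduction}

This paper is about the shape of the spectrum of a two-dimensional Schr\"odinger operator generated by a substitution.

In one dimension the picture is uniform. Damanik and Lenz \cite{DL} showed that minimal substitution systems are linearly repetitive. They deduced that, in the aperiodic case, the associated operators have Cantor spectrum of Lebesgue measure zero. In two dimensions the answer depends on the strength of the potential. The basic example is the square Fibonacci Hamiltonian \cite{DEG,EL}, whose spectrum is the sum $\Sigma_{\lambda_1}+\Sigma_{\lambda_2}$ of two one-dimensional spectra. It is an interval at small coupling \cite{DG11} and a Cantor set at large coupling \cite{DEGT}. This leads to the following question.

\begin{itemize}
\item[(Q)] For which couplings does the spectrum contain an interval?
\end{itemize}

Our main result gives the complete answer: this happens precisely when the Hausdorff dimensions of $\Sigma_{\lambda_1}$ and $\Sigma_{\lambda_2}$ add up to more than one. In that case the intervals are dense in the spectrum. In all other cases, including the critical one, the spectrum has measure zero.

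The closest earlier result is due to Damanik and Gorodetski \cite{DG18} and builds on their work with Solomyak \cite{DGS}. It gives positive Lebesgue measure for almost every pair $(\lambda_1,\lambda_2)$ above the threshold. It does not produce intervals, and it leaves out any prescribed null set of parameters, such as the diagonal $\lambda_1=\lambda_2$. Yessen \cite{Y} found the dimension of $\Sigma_\lambda+\Sigma_\lambda$ for all but countably many $\lambda$. The intervals of \cite{DG11} come from Newhouse's gap lemma, which requires large thickness.

Question (Q) is an instance of a problem of Palis: does the sum of two dynamically defined Cantor sets either have measure zero or contain an interval? Moreira and Yoccoz \cite{MY} proved this for an open and dense set of pairs. Their proof perturbs the sets at random, so it does not apply to a given pair or a given finite-dimensional family; see the discussion in \cite{DGS}. We obtain intervals for \emph{every} pair of Cantor sets above the threshold that satisfy a nonlinearity condition. For sets coming from an area-preserving horseshoe, this condition can be checked at two periodic orbits.

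We construct a measure on the sum and show that it has a continuous density. The construction uses a theorem of Hochman and Shmerkin \cite{HS} and a selection of cylinders in the spirit of Peres and Shmerkin \cite{PS}. If the density oscillated at a very small scale, the contributions of many cylinders would have to be in phase. Two nearly identical cylinders drift out of phase when they are followed to larger scales, so this cannot happen often. This step is a finite version of Ratner's shearing argument \cite{R}, and it is also related to Dolgopyat's method \cite{Do} and to the counting argument of Erd\H{o}s and Kahane \cite{PSS}. The nonlinearity is measured by the Anosov cocycle of Hurder and Katok \cite{HK}. Leclerc \cite{L} first used this cocycle for the Fibonacci Hamiltonian, showing that it is nonzero at an orbit of period two when the coupling is small. We show this, at the same orbit, for all couplings.

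Section~\ref{Notation} contains the statements. The measure is constructed in Section~\ref{Measure} and its density is studied in Section~\ref{Density}. In Section~\ref{Trace} we verify the nonlinearity condition for Fibonacci spectra. Section~\ref{Spectrum} treats the critical case and completes the answer to (Q).

\section{Notation and Statement of the Main Results}\label{Notation}

We first describe the operators and then the Cantor sets to which our method applies.

Let $\Omega\subset\{0,1\}^{\Z}$ be the subshift of the substitution $1\mapsto 10$, $0\mapsto 1$. For $\lambda>0$ and $\omega\in\Omega$, the Fibonacci Hamiltonian acts on $\ell^2(\Z)$ by
$$(H_{\lambda,\omega}u)(n)=u(n+1)+u(n-1)+\lambda\omega(n)u(n).$$
Its spectrum $\Sigma_\lambda$ is a Cantor set that does not depend on $\omega$. We write $d(\lambda)=\dim_H\Sigma_\lambda$. The square Fibonacci Hamiltonian is the operator
\begin{equation}\label{square}
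H_{\lambda_1,\omega_1}\otimes 1+1\otimes H_{\lambda_2,\omega_2}
\end{equation}
on $\ell^2(\Z^2)$. Its spectrum is $\Sigma_{\lambda_1}+\Sigma_{\lambda_2}$.

\begin{theorem}\label{main}
For all $\lambda_1,\lambda_2>0$, the following are equivalent:
\begin{itemize}
\item[{\rm (i)}] $d(\lambda_1)+d(\lambda_2)>1$.
\item[{\rm (ii)}] $\Sigma_{\lambda_1}+\Sigma_{\lambda_2}$ has positive Lebesgue measure.
\item[{\rm (iii)}] $\Sigma_{\lambda_1}+\Sigma_{\lambda_2}$ contains an interval.
\item[{\rm (iv)}] $\Sigma_{\lambda_1}+\Sigma_{\lambda_2}$ is the closure of its interior.
\end{itemize}
If they fail, $\Sigma_{\lambda_1}+\Sigma_{\lambda_2}$ is a Cantor set of Lebesgue measure zero.
\end{theorem}

The next statement strengthens the coexistence of positive-measure spectrum and a singular density of states found in \cite{DG18}.

\begin{coro}\label{cor}
There is a nonempty open interval of couplings $\lambda=\lambda_1=\lambda_2$ for which the spectrum of \eqref{square} is the closure of its interior and is purely singular continuous for almost every $(\omega_1,\omega_2)$.
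\end{coro}

A \emph{Cantor system} consists of a compact interval $I$, a finite alphabet $\mathcal A$ with at least two letters, and $C^{1+\alpha}$ maps $f_a:I\to I$, $a\in\mathcal A$, with $0<f_a'<1$ and disjoint images. Here $0<\alpha<1$. Let $K$ be its attractor. For a word $w=a_1\ldots a_k$ we set
$$f_w=f_{a_1}\circ\dots\circ f_{a_k},\qquad K_w=f_w(K),\qquad r_w=|f_w(I)|/|I|.$$
For nonempty $w$, let $\tau(w)$ be the value of $-\log f_w'$ at the fixed point of $f_w$. We use the usual bounded distortion estimates, such as $r_{vw}\asymp r_vr_w$, without comment.

\begin{definition}
A Cantor system is \emph{twisted} if there are a function $A:\mathcal A^*\to\R$ and a constant $C$ with the following properties.
\begin{itemize}
\item[(T1)] $|A(vw)-A(v)-A(w)|\le C$ and $A(w^k)=kA(w)$ for all $v,w,k$, and the ratio $A(w)/\tau(w)$ is not constant.
\item[(T2)] Let $v,v'$ be words of equal length with different last letters, and put $h=f_{v'}\circ f_v^{-1}$. There is a function $\sigma$ of constant sign on $K_v$, with $C^{-1}\le|\sigma|r_v\le C$, such that
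$$\left|\frac{h(x+u)-h(x)}{h'(x)}-u-\sigma(x)A(w)u^2\right|\le \frac{Cu^2}{r_v}$$
whenever $x$ and $x+u$ are distinct points of $K_v$ and $w$ is the longest word such that both lie in $K_{vw}$.
\end{itemize}
\end{definition}

\begin{theorem}\label{sum}
Let $K_1,K_2$ be attractors of twisted Cantor systems with $\dim_HK_1+\dim_HK_2>1$. Then $K_1+K_2$ carries a probability measure with a continuous density. In particular, it contains an interval.
\end{theorem}

\begin{remark}
(a) No relation between the two systems is assumed. They may coincide.\\[1mm]
(b) The proof of Proposition~\ref{fibtwisted} works for any horseshoe of a smooth area-preserving surface diffeomorphism, provided the ratio of the first Birkhoff invariant to the logarithm of the multiplier differs at two periodic orbits. The sets cut out by its stable lamination on transversal curves then contain twisted attractors of nearly full dimension.\\[1mm]
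(c) Theorem~\ref{main} does not count the gaps above the threshold. Of the conjectured Cantorval structure at intermediate coupling (see \cite{DGS}), it establishes the density of the interior only.
\end{remark}

\section{A Measure on the Sum}\label{Measure}

In this section and the next, we fix two twisted systems, indexed by $i=1,2$, with a common exponent $\alpha$. Let $d_i=\dim_HK_i$. Our aim here is a random rule for refining products of cylinders so that their images under addition are evenly spread.

The first lemma does not depend on the values of $d_1,d_2$.

\begin{lemma}\label{dense}
For every $\delta>0$ there are words $w_i\in\mathcal A_i^*$ such that, for every $l_0$, the set $\{l_1\tau(w_1)-l_2\tau(w_2):l_1,l_2\ge l_0\}$ is $\delta$-dense in $\R$.
\end{lemma}

\begin{proof}
Fix $w_2$. If no $w_1$ works, all ratios $\tau(w_1)/\tau(w_2)$ are rational with bounded denominators. So all values of $\tau$ for the first system lie in some $c\Z$, $c>0$. By Liv\v{s}ic's theorem \cite{PP}, there is a continuous $\varphi:K_1\to\R/c\Z$ with $\log f_a'=\varphi\circ f_a-\varphi$ modulo $c$ on $K_1$. For $v,v',h$ as in (T2) and $x,\tilde x\in K_v$, the distance from $\log(h'(\tilde x)/h'(x))$ to $c\Z$ therefore tends to zero as $|v|\to\infty$.

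By (T1) we can choose $w$ with $|A(w)|$ large and $|A(w)|r_w$ small. Take $x,\tilde x$ whose smallest common cylinder is $K_{vw}$, and apply (T2) at both points. As $\sigma$ has constant sign, we get $|\log(h'(\tilde x)/h'(x))|\asymp|A(w)|r_w$ uniformly in $v$. This is a contradiction.
\end{proof}

From now on, assume $D=d_1+d_2>1$ and put $\gamma=(D-1)/2$. Let $\nu_i$ be the ergodic Gibbs measure on $K_i$ with $\nu_i(K_w)\asymp r_w^{d_i}$.

We use the following case of \cite[Theorem~1.4]{HS}: if the differences $\tau(w_1)-\tau(w_2)$ for two Cantor systems are dense in $\R$, then the convolution of Gibbs measures on their attractors has dimension equal to the minimum of $1$ and the sum of their dimensions. The conjugate of a Cantor system by an increasing $C^{1+\alpha}$ diffeomorphism $g_i$ is again a Cantor system after passing to an iterate. By Lemma~\ref{dense}, the measure $\nu=(g_1)_*\nu_1*(g_2)_*\nu_2$ thus satisfies
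\begin{equation}\label{hs}
\liminf_{r\to0}\frac{\log\nu([t-r,t+r])}{\log r}\ge1\quad\text{for $\nu$-almost every $t$.}
\end{equation}

Let $\mathcal G_i$ be the set of increasing embeddings $g:I_i\to\R$ for which the $\alpha$-H\"older seminorm of $\log g'$ is at most a fixed constant. We take this constant so large that $\mathcal G_i$ is invariant under $g\mapsto g\circ f_a$. Write $|g|=|g(I_i)|$. After a common rescaling, we have $|I_i|\le1$. Choose $c_0>0$ such that $|I_i|\ge c_0$ and $|g\circ f_a|\ge4c_0|g|$ for all $g\in\mathcal G_i$ and $a\in\mathcal A_i$.

Let $Z$ be the space of pairs $z=(g_1,g_2)\in\mathcal G_1\times\mathcal G_2$ with $c_0\le|g_i|\le1$, taken modulo translations. It is compact in the metric $\max_i\|\log g_i'-\log\tilde g_i'\|_\infty$. For a pair of words $\bw=(w_1,w_2)$ we write
$$z\bw=(g_1\circ f_{w_1},g_2\circ f_{w_2}),\quad J(z)=g_1(I_1)+g_2(I_2),\quad A(\bw)=(A_1(w_1),A_2(w_2)).$$
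For $0<r\le1/2$, the \emph{$r$-cut} at $z$ of a pair of infinite words is the pair of shortest prefixes with $|g_i\circ f_{w_i}|\le r/2$. It satisfies
\begin{equation}\label{size}
2c_0r\le|g_i\circ f_{w_i}|\le r/2,\qquad i=1,2.
\end{equation}

By the subadditive ergodic theorem, $A_i(w)/\log(1/r_w)$ converges to a constant $\bar a_i$ along the prefixes $w$ of $\nu_i$-almost every point. Put $\bar a=(\bar a_1,\bar a_2)$. Given $\eps_0,\eps_1>0$, call a probability vector $P$ on pairs of words \emph{$(z,r,B)$-balanced} if, for all $\bw$ in its support and all $t\in\R$,
\begin{gather*}
P(\bw)\le e^Br^{D-\eps_0},\qquad |A(\bw)-\bar a\log(1/r)|\le\eps_1\log(1/r)+B,\\
P\{\bw':\dist(t,J(z\bw'))\le r\}\le e^Br^{1-\eps_0}.
\end{gather*}

\begin{lemma}\label{balanced}
Given $\eps_0,\eps_1>0$, there is $B$ such that for every $z\in Z$ and $r\le1/2$ some $(z,r,B)$-balanced vector is supported on pairs satisfying \eqref{size}.
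\end{lemma}

\begin{proof}
Let $B_0$ bound $|A(\bw\bw')-A(\bw)-A(\bw')|$. Fix $z$. By Egorov's theorem, there is a set $Y\subset K_1\times K_2$ of $\nu_1\times\nu_2$-measure at least $1/2$ on which both \eqref{hs}, at $t=g_1(x_1)+g_2(x_2)$, and the convergence to $\bar a$ hold uniformly. Let $P$ be the distribution of the $r_z$-cut of a point drawn from the normalized restriction of $\nu_1\times\nu_2$ to $Y$.

For small $r_z$, this vector is $(z,r_z,-B_0-2)$-balanced. For all $z'$ in a neighborhood of $z$ it is then $(z',r_z,-B_0)$-balanced, and $r_z^{-1}z'\bw\in Z$ on its support. Cover $Z$ by finitely many such neighborhoods, and let $r_*$ be the least of the corresponding numbers $r_z$.

For $r>r_*/2$, a point mass at any $r$-cut proves the lemma with a suitable $B$. For smaller $r$ we use induction, keeping the same $B$. Given $z'$, draw $\bw$ from the vector attached to a neighborhood containing $z'$. Then append a pair drawn from an $(r_z^{-1}z'\bw,r/r_z,B)$-balanced vector. The concatenation determines $\bw$, because the cuts at $z$ form a prefix-free set in each coordinate. The two bounds on probabilities multiply. The errors in $A$ add, with an extra term at most $B_0$. Hence the result is $(z',r,B)$-balanced.
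\end{proof}

For $\rho>0$, let $W$ be the finite set of pairs $\bw$ such that $\rho^{-1}z\bw\in Z$ for some $z\in Z$. Then $\#W=O(\rho^{-2})$, and the words involved have length $O(\log(1/\rho))$.

\begin{prop}\label{rule}
Let $0<\eps<\gamma$. For every sufficiently small $\rho$ there are probability vectors $P_z^0,P_z^1$ on $W$, Lipschitz in $z\in Z$, such that:
\begin{itemize}
\item[{\rm (a)}] $\rho^{-1}z\bw\in Z$ whenever $P_z^e(\bw)>0$.
\item[{\rm (b)}] $P_z^e(\bw)\le\rho^{1+\gamma}$ for all $\bw$.
\item[{\rm (c)}] $P_z^e\{\bw:\dist(t,J(z\bw))\le\rho\}\le\rho^{1-\eps}$ for all $t$.
\item[{\rm (d)}] For every $\sigma\in\R^2$ there is $e\in\{0,1\}$ such that $|\sigma\cdot A(\bw^1\cdots\bw^k)|\ge k|\sigma|$ whenever each $\bw^l$ lies in the support of some $P^e_z$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\eps_0=\eps/3$. By (T1), the vectors
$$(1-\eps_0)\bar a+\eps_0\big(A_1(p_1)/\tau(p_1),\,A_2(p_2)/\tau(p_2)\big),$$
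with $p_1,p_2$ nonempty words, include the vertices of a nondegenerate rectangle. Choose two linearly independent ones, $a^0$ and $a^1$. Then choose $\eps_1$ with $\max_e|\sigma\cdot a^e|\ge4\eps_1|\sigma|$ for all $\sigma$.

Given $z$ and $e$, take the $\rho^{\eps_0}$-cut of the pair $(p_1^\infty,p_2^\infty)$ belonging to $a^e$. Append a pair drawn according to Lemma~\ref{balanced} with $r=\rho^{1-\eps_0}$. For small $\rho$, the resulting vector satisfies \eqref{size} with $r=\rho$, it satisfies (b), and it satisfies (c) with a factor $3$ to spare. On its support,
$$|A(\bw)-a^e\log(1/\rho)|\le2\eps_1\log(1/\rho),$$
which gives (d) once $2\eps_1\log(1/\rho)\ge B_0+1$. The same vector works in a neighborhood of $z$. All four properties survive convex combinations, so a finite Lipschitz partition of unity on $Z$ completes the proof.
\end{proof}

Let $M$ be a large integer. We draw a sequence of pairs $\bw^1,\bw^2,\ldots$ as follows. A \emph{node} of generation $j$ is an initial segment $\bv=(\bw^1,\dots,\bw^j)$. It determines concatenated words $v_1,v_2$, an interval $J_\bv=f_{v_1}(I_1)+f_{v_2}(I_2)$, and a state $z(\bv)=\rho^{-j}(f_{v_1},f_{v_2})\in Z$. The next pair is drawn from $P^e_{z(\bv)}$, where $e\equiv\lfloor j/M\rfloor \pmod 2$.

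Let $\mu$ be the law of the sequence. The sequence codes a point $(x_1,x_2)\in K_1\times K_2$, and we let $\bar\mu$ be the law of $x_1+x_2$.

\section{Continuity of the Density}\label{Density}

We now prove Theorem~\ref{sum} by showing that $\bar\mu$ has a continuous density. Assuming that a high-frequency part of $\bar\mu$ is large at some point, we will bound the size of a certain set of nodes from below (Lemma~\ref{many}) and from above (Lemmas~\ref{drift} and~\ref{split}). The two bounds will be incompatible.

The parameters are chosen in the following order. First, fix $\eps>0$ with
\begin{equation}\label{epsilon}
\eps\,(1+60/\alpha+1000/\gamma)<\gamma.
\end{equation}
Then fix $\rho$ small, then a small number $\eta$, and then $M$ large. Unless stated otherwise, the constants in $C$, $O(\cdot)$ and $\asymp$ may depend on $\rho$, but not on $\eta$ or $M$. The symbol $o(\cdot)$ refers to $n\to\infty$ with these parameters fixed, and it is uniform in everything else.

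Let $\psi$ be a real even Schwartz function such that $\hat\psi(\xi)=\int\psi(u)e^{-i\xi u}du$ equals $1$ on $[-1/2,1/2]$ and vanishes outside $[-1,1]$. Put $\phi(u)=\psi(u)-\rho\psi(\rho u)$, so that $\hat\phi$ is supported in $\{\rho/2\le|\xi|\le1\}$. With $\langle u\rangle=1+|u|$, we use the Hilbert norm
$$\|G\|^2=\int_\R|G(u)|^2\langle u\rangle^{-6}\,du.$$
Translations by at most $1$ are uniformly bounded in this norm, and
$$\|\phi(\cdot-y)\|+\|\phi'(\cdot-y)\|\le C\langle y\rangle^{-3}.$$

\begin{lemma}\label{shift}
Let $G$ be bounded, with Fourier transform supported in $\{\rho/2\le|\xi|\le1\}$. Then $|G(0)|\le C\|G\|$, and
$$|\delta|\,\|G\|\le C\|G(\cdot-\delta)-\kappa G\|\qquad\text{for all $\kappa\in\R$ and $|\delta|\le1$}.$$
\end{lemma}

\begin{proof}
Let $\chi$ be smooth, equal to $1$ on this set, and supported in $\{\rho/4\le|\xi|\le2\}$. The first claim follows from $G=\check\chi*G$. On the support of $\chi$ we have $|e^{-i\delta\xi}-\kappa|\ge|\sin\delta\xi|\ge|\delta|/C$. Hence the multipliers $\delta\chi(\xi)/(e^{-i\delta\xi}-\kappa)$, $\delta\ne0$, form a bounded set of Schwartz functions. The corresponding convolutions are uniformly bounded for $\|\cdot\|$, which gives the second claim.
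\end{proof}

Put $\Gamma_n=\sup_x\rho^{-n}\bar\mu([x,x+\rho^n])$, and note that $\Gamma_n\ge1/3$. Given $n$ and $t\in\R$, let $y=\rho^{-n}(x_1+x_2-t)$. For each node $\bv$ define
$$G_\bv=\E_\mu[\phi(\cdot-y)\mid\bv],\qquad m_\bv=\E_\mu[\langle y\rangle^{-2}\mid\bv].$$
For the root $\emptyset$ we have $m_\emptyset\le C\rho^n\Gamma_n$. The heart of the proof is the following estimate.

\begin{prop}\label{key}
For all large $n$ and all $t$, we have $\|G_\emptyset\|<n^{-2}\rho^n\Gamma_n$.
\end{prop}

Until its proof is complete, we assume that $n$ is large and that
\begin{equation}\label{contra}
\|G_\emptyset\|\ge n^{-2}\rho^n\Gamma_n.
\end{equation}

Nodes of generation $n$ are called \emph{leaves}, and $V^j$ denotes the ancestor in generation $j$ of a leaf $V$. Fix points $\xi_i\in K_i$. The \emph{base point} of $V$ is $(f_{V_1}(\xi_1),f_{V_2}(\xi_2))$, and $y_V$ is the value of $y$ there.

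We introduce a probability $Q$ on leaves that follows the main contributions to $G_\emptyset$. The \emph{checkpoints} are $n$ and the multiples of $\lfloor\sqrt n\rfloor$ in $[0,n)$. For $j<n$, let $j^+$ be the first checkpoint larger than $j$. For $\bv$ of generation $j$, put
$$s_\bv=\sum_{\hat\bv}\mu(\hat\bv\mid\bv)\|G_{\hat\bv}\|,$$
where $\hat\bv$ runs over its descendants in generation $j^+$. For leaves put $s_V=\|G_V\|$. Then $\|G_\bv\|\le s_\bv\le Cm_\bv$. We define $Q$ from one checkpoint to the next by
\begin{equation}\label{Q}
Q(\hat\bv\mid\bv)=\mu(\hat\bv\mid\bv)\|G_{\hat\bv}\|/s_\bv.
\end{equation}
This formula then holds also for nodes $\bv$ between checkpoints. Write $\kappa_\bv=\|G_\bv\|/s_\bv\le1$. For a node $\bv$ of generation $j$ with $Q(\bv)>0$, multiplication gives
\begin{equation}\label{Qbound}
Q(\bv)=\frac{\mu(\bv)s_\bv}{\|G_\emptyset\|}\prod_l\kappa_{\bv^l}\le\frac{\mu(\bv)s_\bv}{\|G_\emptyset\|},
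\end{equation}
where $l$ runs over the checkpoints with $l\le j$ and $l<n$.

Write $e_\bv=G_\bv/\|G_\bv\|$ when $G_\bv\ne0$. A node $\bv$ of generation $j<n$ with $Q(\bv)>0$ is \emph{good} if it has the following properties.
\begin{itemize}
\item[(G1)] $j^+-j\ge n^{1/4}$ and $s_\bv\ge n^{-5}\max(m_\bv,\rho^{n-j})$.
\item[(G2)] $\E_Q[\|e_{V^{j^+}}-e_{V^l}\|^2\mid V^j=\bv]\le n^{-1/4}$, where $l$ is the last checkpoint with $l\le j$.
\item[(G3)] There are three children $\bv\bw$, each with $Q(\bv\bw\mid\bv)\ge\eps/\#W$, whose first intervals $f_{v_1w_1}(I_1)$ are pairwise disjoint.
\end{itemize}
Let $\mathcal V$ be the set of leaves $V$ such that $Q(V)>0$, $|y_V|\le2n^6$, and all but at most $8\eps n/\gamma$ of the nodes $V^0,\dots,V^{n-1}$ are good.

\begin{lemma}\label{many}
We have $\#\mathcal V\ge C^{-1}n^{-2}\rho^{-\gamma n}$.
\end{lemma}

\begin{proof}
By \eqref{contra}, \eqref{Qbound} and Proposition~\ref{rule}(b),
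\begin{equation}\label{leaf}
Q(V)\le Cn^2\rho^{-n}\mu(V)\le Cn^2\rho^{\gamma n}.
\end{equation}
It is therefore enough to show that $Q(\mathcal V)\ge1/2$. We treat the three conditions in turn.

\emph{Condition} (G1). In each generation, the nodes with $s_\bv<n^{-5}m_\bv$ have $Q$-probability at most $n^{-5}m_\emptyset/\|G_\emptyset\|=O(n^{-3})$. Every other node has a continuation with $|y|\le n^6$, because $s_\bv\le C\E_\mu[\langle y\rangle^{-3}\mid\bv]$. In particular, $|y_V|\le2n^6$ with probability $1-o(1)$.

Call a node of generation $j$ \emph{near} if $\dist(t,J_\bv)\le\rho^j$. We have just seen that, for $j\le n-n^{1/4}+1$, the node $V^j$ is near with probability $1-O(n^{-3})$. The near nodes have $\mu$-measure at most $C\rho^j\Gamma_n$. By \eqref{Qbound}, those among them with $s_\bv<n^{-5}\rho^{n-j}$ have $Q$-probability $O(n^{-3})$. Only $O(n^{3/4})$ generations have $j^+-j<n^{1/4}$. So the expected number of failures of (G1) is $o(n)$.

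\emph{Condition} (G2). At a checkpoint $l$ we have $\E_Q[e_{V^{l^+}}\mid V^l]=\kappa_{V^l}e_{V^l}$. Jensen's inequality and \eqref{Qbound} give
\begin{align*}
\sum_l\E_Q\|e_{V^{l^+}}-e_{V^l}\|^2&=2\sum_l\E_Q(1-\kappa_{V^l})\le2\log\E_Q\prod_l\kappa_{V^l}^{-1}\\
&\le2\log\frac{Cm_\emptyset}{\|G_\emptyset\|}\le C\log n.
\end{align*}
By Markov's inequality, the expected number of failures of (G2) is $O(n^{3/4}\log n)$.

\emph{Condition} (G3). Let $H_\bv$ be the relative entropy of the $Q$-distribution of the children of $\bv$ with respect to their $\mu$-distribution, with logarithms to the base $1/\rho$. The chain rule and \eqref{leaf} give
\begin{equation}\label{entropy}
\sum_{j<n}\E_QH_{V^j}\le n+O(\log n).
\end{equation}
For every set $B$ of children,
$$H_\bv\ge Q(B\mid\bv)\log_{1/\rho}\big(1/\mu(B\mid\bv)\big)-\log_{1/\rho}2.$$
Let $p_\bv$ be the conditional $Q$-probability that the child is not near. Taking $B$ to be the set of near children and using Proposition~\ref{rule}(c), we get $H_\bv\ge1-2\eps-p_\bv$.

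Both intervals of a child have length between $c_0\rho^{j+1}$ and $\rho^{j+1}$. So the first interval of a near child meets the first intervals of at most $C_1$ near children, where $C_1$ does not depend on $\rho$. We may assume $4C_1\le\rho^{-\eps}$. Suppose that (G3) fails, and let $B$ consist of the near children of conditional $Q$-probability at least $\eps/\#W$. Then $\#B\le2C_1$, so $\mu(B\mid\bv)\le2C_1\rho^{1+\gamma}$, while $Q(B\mid\bv)\ge1-\eps-p_\bv$. Hence $H_\bv\ge1+\gamma-3\eps-2p_\bv$.

Since $\sum_j\E_Qp_{V^j}=o(n)$, it follows from \eqref{entropy} that the expected number of failures of (G3) is at most $3\eps n/\gamma+o(n)$. Markov's inequality now gives $Q(\mathcal V)\ge5/8-o(1)$.
\end{proof}

We turn to the upper bound. The \emph{type} of $V\in\mathcal V$ records the lengths of all the words in its $n$ pairs and the set of generations in which it is good. For small $\rho$, there are at most $\rho^{-\eps n}$ types, and $\#W\le\rho^{-3}$.

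Let $V,V'$ have the same type, and let $(x_1,x_2)$ be the base point of $V$. If $V_i\ne V_i'$, remove the longest common suffix of these words, leaving $o_i$ and $o_i'$. Put
$$h_i=f_{o_i'}\circ f_{o_i}^{-1},\qquad \theta_i=h_i'(x_i)=f_{V_i'}'(\xi_i)/f_{V_i}'(\xi_i),\qquad\sigma_i=\theta_i\,\sigma(x_i),$$
where $\sigma(x_i)$ comes from (T2). If $V_i=V_i'$, let $o_i$ be empty, $h_i$ the identity, $\theta_i=1$ and $\sigma_i=0$. From now on, $\sigma$ denotes the vector $(\sigma_1,\sigma_2)$. We have $\theta_i\asymp1$, and (T2) gives
\begin{equation}\label{sigma}
|\sigma|\asymp\rho^{-l}\quad\text{if the last pair in which $V$ and $V'$ differ is the $l$th.}
\end{equation}

Suppose that $V,V'$ have the same pairs after the $j$th. Write $V_i^j=o_iw_i^{(j)}$ and set
\begin{gather*}
q_j=\sigma_1A_1(w_1^{(j)})+\sigma_2A_2(w_2^{(j)}),\\
N_j=\rho^{-n}\big(\rho^j|\theta_1-\theta_2|+\rho^{2j}|q_j|+\rho^{2j}|\sigma|\big).
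\end{gather*}
By (T1), $|q_j|\le Cn|\sigma|$ and $|q_l-q_j|\le C|l-j||\sigma|$. In particular, $N_l\le CN_j$ for $l\ge j$. We call $V,V'$ \emph{$j$-close} if they have the same type, have the same pairs after the $j$th, and satisfy
$$|y_V-y_{V'}|\le\eta,\qquad\max_i|\log\theta_i|\le\rho^{3\eps n},\qquad N_j\le\eta.$$
Let $n_1$ be the largest multiple of $2M$ with $n_1+2M\le(1-3\eps/\alpha)n$.

\begin{lemma}\label{drift}
Let $V,V'$ be $j$-close, let $j\le l\le n_1+2M$, and suppose that generation $l$ is good for their type. Then
$$\rho^l|\theta_1-\theta_2|+\rho^{2l}|q_l|\le C\rho^{2l}|\sigma|+o(\rho^n).$$
\end{lemma}

\begin{proof}
Put $\bv=V^l$ and $\bv'=(V')^l$. Let $b$ be an infinite sequence of pairs. Appending it to $\bv$ and to $\bv'$ gives two points, which we write as $(x_i+u_i)_{i=1,2}$ and $(h_i(x_i+u_i))_{i=1,2}$. Let $y(b),y'(b)$ be the values of $y$ at these points, and let $\Delta(b)=y'(b)-y(b)$. We will expand $\Delta$, show that it translates the contributions of small cylinders, and deduce that it is almost constant.

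\emph{Step 1: Expansion of $\Delta$.} For every word $w$ we have $A_i(w_i^{(l)}w)=A_i(w_i^{(l)})+O(1+|w|)$, and $(1+|w|)r_w$ is bounded. So (T2) gives
\begin{equation}\label{taylor}
h_i(x_i+u_i)=h_i(x_i)+\theta_iu_i+\sigma_iA_i(w_i^{(l)})u_i^2+O(\rho^{2l}|\sigma|).
\end{equation}
Moreover, $u_1+u_2=\rho^n(y(b)-y_V)$ and $\rho^l|\sigma|\le C\rho^{n-l}\le C\rho^{3\eps n/\alpha}$. Adding the two expansions, we obtain
\begin{equation}\label{Delta}
\begin{split}
\Delta(b)={}&y_{V'}-y_V+\rho^{-n}\big((\theta_1-\theta_2)u_1+q_lu_1^2+O(\rho^{2l}|\sigma|)\big)\\
&+O\big(n\rho^{3\eps n}(|y(b)|+n^6)\big).
\end{split}
\end{equation}
We fix $\eta$ so small that this implies $|\Delta(b)|\le1/2$ when $|y(b)|\le n^6$. It also implies $|y'(b)|\ge|y(b)|/2$ when $|y(b)|>n^6$.

Let $c$ run over the finite sequences of $l^+-l$ pairs. If some $b$ beginning with $c$ has $|y(b)|\le n^6$, choose one, call it $b_c$, and put $\Delta_c=\Delta(b_c)$. Otherwise put $\Delta_c=0$.

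Applying (T2) at $x_i$ and at any other point of $K_{v_i}$ shows that all difference quotients of $h_i$ on $K_{v_i}$ equal $\theta_i+O(n\rho^l|\sigma|)$. Also, $|\theta_1-\theta_2|\le C\rho^{n-l}$. If $b$ begins with $c$ and $|y(b)|\le n^6$, it follows that
\begin{equation}\label{constant}
|\Delta(b)-\Delta_c|\le Cn\rho^{l^+-l}+Cn^7\rho^{3\eps n}\le n^{-6}.
\end{equation}

\emph{Step 2: Comparison of contributions.} Put $F_c=\mu(\bv c\mid\bv)G_{\bv c}$ and $F_c'=\mu(\bv'c\mid\bv')G_{\bv'c}$, with the value $0$ when the probability vanishes. We claim that
\begin{equation}\label{compare}
\sum_c\|F_c'-F_c(\cdot-\Delta_c)\|=o(s_\bv).
\end{equation}
By bounded distortion, the distance between the states $z(\bv)$ and $z(\bv')$ is at most
$$\max_i|\log\theta_i|+C(\rho^l|\sigma|)^\alpha\le C\rho^{3\eps n}.$$
Appending the same pair to both nodes does not increase this distance. We can therefore couple their random continuations $b,b'$ step by step so that, as long as they have agreed, they separate at the next step with probability at most $C\rho^{3\eps n}$. Let $\mathcal E$ be the event that they separate within $2n$ steps.

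For $y(b)$ to lie in a given unit interval, each of the first $n-l$ steps must fall in a set of conditional probability at most $\rho^{1-\eps}$, by Proposition~\ref{rule}(c). The same holds for $y'(b')$. We use this bound at every step except the one at which the sequences separate. Summing over that step and over unit intervals gives
$$\E\big[1_{\mathcal E}\big(\langle y(b)\rangle^{-3}+\langle y'(b')\rangle^{-3}\big)\big]\le Cn\rho^{3\eps n}\rho^{(1-\eps)(n-l)}.$$
This is $o(s_\bv)$ by (G1).

Outside $\mathcal E$, both sequences begin with the same $c$, and $|y'(b')-y'(b)|\le2\rho^n$. Using \eqref{constant} if $|y(b)|\le n^6$, and the decay of both terms otherwise, we get
$$\|\phi(\cdot-y'(b'))-\phi(\cdot-y(b)-\Delta_c)\|\le Cn^{-6}\langle y(b)\rangle^{-2}.$$
The expectation of the right side is $Cn^{-6}m_\bv=o(s_\bv)$, again by (G1). This proves \eqref{compare}. In the same way, the sum of $\|F_c\|$ over those $c$ for which $b_c$ does not exist is $o(s_\bv)$.

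\emph{Step 3: The translations agree.} By \eqref{compare}, $s_{\bv'}\le Cs_\bv$. By \eqref{Q} and (G2), there are unit vectors $e,e'$, to which Lemma~\ref{shift} applies, such that
$$\sum_c\big\|F_c-\|F_c\|e\big\|+\sum_c\big\|F'_c-\|F'_c\|e'\big\|=o(s_\bv).$$
Together with \eqref{compare}, this yields
$$\sum_c\big\|\,\|F_c'\|e'-\|F_c\|e(\cdot-\Delta_c)\big\|=o(s_\bv).$$
For each of the three children in (G3), the norms $\|F_c\|$ with $c$ passing through that child add up to at least $\eps s_\bv/\#W$. So for each of them there is such a $c$ for which $b_c$ exists and $\|\kappa e'-e(\cdot-\Delta_c)\|=o(1)$ for some $\kappa\asymp1$. By Lemma~\ref{shift}, the three numbers $\Delta_c$ differ by $o(1)$.

The three corresponding values of $u_1$ lie in $[-\rho^l,\rho^l]$. Their mutual distances are at least $\rho^l/C$, because they come from disjoint cylinders of size comparable to $\rho^{l+1}$. By \eqref{Delta}, the polynomial $(\theta_1-\theta_2)u+q_lu^2$ takes the same value at these three points up to $O(\rho^{2l}|\sigma|)+o(\rho^n)$. Lagrange interpolation gives the lemma.
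\end{proof}

The next lemma passes from one generation to an earlier one. Part (a) is the reason for alternating between two rules in the construction of $\mu$.

\begin{lemma}\label{split}
Let $j\le n_1$ be a positive multiple of $2M$, and let $\mathcal U$ be a set of pairwise $j$-close leaves.
\begin{itemize}
\item[{\rm (a)}] If fewer than $M/4$ generations in $[j,j+2M)$ fail to be good for their type, then these leaves are pairwise $(j-2M)$-close.
\item[{\rm (b)}] In any case, $\mathcal U$ can be divided into at most $\rho^{-30M}$ sets of pairwise $(j-2M)$-close leaves.
\end{itemize}
\end{lemma}

\begin{proof}
For any two leaves in $\mathcal U$ we have $|\sigma|\le\rho^{n-2j}$. By \eqref{sigma}, they agree in all pairs of index larger than $2j-n+M$. For large $n$ this number is less than $j-2M$, so $N_{j-2M}$ is defined.

(a) Take two of the leaves, and choose $e$ for their vector $\sigma$ as in Proposition~\ref{rule}(d). The rule $P^e$ is used on one half of $[j,j+2M)$. This half contains good generations $l,l'$ with $l'-l\ge M/2$. By (T1) and Proposition~\ref{rule}(d),
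$$|q_{l'}-q_l|\ge(M/2-C)|\sigma|.$$
On the other hand, Lemma~\ref{drift} gives $|q_l|+|q_{l'}|\le C|\sigma|+o(\rho^{n-2j})$. As $M$ is large, we conclude that $|\sigma|=o(\rho^{n-2j})$. A second use of Lemma~\ref{drift} gives $N_l=o(1)$, and hence $N_{j-2M}=o(1)$.

(b) We divide $\mathcal U$ three times. First, fix the pairs with index in $(2j-n-5M,\,2j-n+M]$. This produces at most $\rho^{-18M}$ sets, and in each of them $|\sigma|\le C\rho^{n-2j+5M}$.

Second, $\log(\theta_1/\theta_2)$ is the difference of the values of one function at $V'$ and at $V$. The range of this function on $\mathcal U$ has diameter $O(\rho^{n-j})$. Cutting it into $\lceil\rho^{-3M}\rceil$ equal parts, we achieve $|\theta_1-\theta_2|\le C\rho^{n-j+3M}$.

Third, for three leaves in one of the resulting sets we have
\begin{equation}\label{cocycle}
q_j(V,V'')=q_j(V,V')+q_j(V',V'')+O(\rho^{n-2j+5M}).
\end{equation}
To see this, use \eqref{taylor} with $l=j$ at a point where $|u_i|\asymp\rho^j$, and note that the map $h_i$ for $(V,V'')$ is the composition of the other two. The quadratic coefficients, which are $O(n|\sigma|)$, add up to factors $1+O(n\rho^{3\eps n})$. This gives \eqref{cocycle}.

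Now fix $V$ in each set and cut the range of $q_j(V,\cdot)$, which lies in $[-\rho^{n-2j},\rho^{n-2j}]$, into $\lceil\rho^{-5M}\rceil$ equal parts. By \eqref{cocycle}, $|q_j|\le C\rho^{n-2j+5M}$ within each part. Altogether, $N_{j-2M}\le CM\rho^M\le\eta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
Put $k=n-n_1=3\eps n/\alpha+o(n)$. Divide the leaves of a given type according to their last $3k$ pairs, the two numbers $\log f_{V_i}'(\xi_i)$ to precision $\rho^{2k}$, and $y_V$ to precision $\eta$. This produces at most $\rho^{-14k}$ sets. In each of them $|\sigma|\le C\rho^{3k-n}$, and so $N_{n_1}\le Cn\rho^k$. Each set therefore consists of pairwise $n_1$-close leaves.

Apply Lemma~\ref{split} for $j=n_1,n_1-2M,\dots,2M$. By the definition of $\mathcal V$, part (a) applies for all but at most $32\eps n/(\gamma M)$ values of $j$. Leaves that are $0$-close are equal. Hence
$$\log_{1/\rho}\#\mathcal V\le\eps n+14k+960\,\eps n/\gamma.$$
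By \eqref{epsilon}, this contradicts Lemma~\ref{many} for large $n$. So \eqref{contra} is false.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sum}]
Let $\psi_n=\rho^{-n}\psi(\rho^{-n}\cdot)$. Then $G_\emptyset(0)=\rho^n\big((\psi_n-\psi_{n-1})*\bar\mu\big)(t)$. By Lemma~\ref{shift} and Proposition~\ref{key},
$$\|\psi_n*\bar\mu-\psi_{n-1}*\bar\mu\|_\infty\le Cn^{-2}\Gamma_n$$
for large $n$. Choose a Schwartz function $\chi\ge0$ with $\chi\ge1$ on $[-1,1]$ and $\hat\chi$ supported in $[-1/2,1/2]$. Since $\chi=\chi*\psi$, rescaling gives $\Gamma_n\le C\|\psi_n*\bar\mu\|_\infty$.

As $\sum n^{-2}<\infty$, the two inequalities show first that $\|\psi_n*\bar\mu\|_\infty$ is bounded, and then that $\psi_n*\bar\mu$ converges uniformly. The limit is a continuous density for $\bar\mu$. The set where it is positive is open, nonempty, and contained in $K_1+K_2$.
\end{proof}

\section{The Fibonacci Trace Map}\label{Trace}

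The goal of this section is to find twisted Cantor systems inside $\Sigma=\Sigma_\lambda$. We fix $\lambda>0$ and put $d=d(\lambda)$.

The trace map $T(x,y,z)=(xy-z,x,y)$ preserves the smooth surface
$$S=\{x^2+y^2+z^2-xyz=4+\lambda^2\},$$
which contains the line $\ell(E)=(E-\lambda,E,2)$. Dividing the volume form by the differential of the cubic gives an area form on $S$. Since $\det DT=-1$, the map $T$ reverses this form and $F=T^2$ preserves it. We need the following known results.

\begin{itemize}
\item $E\in\Sigma$ if and only if the forward orbit of $\ell(E)$ is bounded, and the bound is uniform on $\Sigma$ \cite{S}.
\item The set $\Lambda\subset S$ of points with bounded full orbit is a transitive, locally maximal hyperbolic Cantor set \cite{Can,Cas,DG09}.
\item The line $\ell$ is transversal to the stable lamination of $\Lambda$ \cite{DGY}.
\end{itemize}

We recall what the standard theory of horseshoes \cite[Chapter~4 and Appendices~1,~2]{PT} then provides. Cover a neighborhood of $\Lambda$ by small disjoint Markov boxes, and fix one of them, $R$. By the inclination lemma, $\Sigma$ is covered by finitely many intervals that some $T^{k_0}\circ\ell$ maps to arcs crossing a box in the unstable direction. A \emph{piece} is a subinterval $J$ obtained by prescribing a further finite sequence of boxes that ends with $R$. The corresponding arc $\gamma_J=T^k\circ\ell|_J$ crosses $R$.

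\begin{itemize}
\item[(P1)] After rescaling the pieces to unit length, the arcs $\gamma_J$ are bounded in $C^2$, have speed bounded below, and are uniformly transversal to the stable leaves. Stable holonomy in $R$ extends to $C^{1+\alpha}$ diffeomorphisms $J\to J'$ that map $\Sigma\cap J$ onto $\Sigma\cap J'$ and are uniformly bounded after rescaling.
\item[(P2)] We have $0<d<1$. For $E\in\Sigma$ and $r\le1$, the set $\Sigma\cap[E-r,E+r]$ has $d$-dimensional Hausdorff measure $\asymp r^d$, and $[E-r,E+r]$ contains a piece of length $\asymp r$. For a piece $J$, the measure of $\Sigma\cap J$ is $\asymp|J|^d$.
\item[(P3)] Let $I$ be a piece. The loops $a$ of $N$ boxes from $R$ to $R$ define disjoint pieces $I_a\subset I$. We have $\sum_a|I_a|^d\asymp|I|^d$, uniformly for $N$ a multiple of a suitable integer.
\end{itemize}

The function $A$ will come from the Anosov cocycle \cite{HK}, which we describe in a form suited to (T2). For $p\in\Lambda$, let $\gamma_p^u,\gamma_p^s$ be the smooth parametrizations of the local unstable and stable manifolds in which $F$ acts linearly. Normalize them so that their tangent vectors at $p$ span oriented area $1$. They are uniformly bounded in every $C^k$ and can be chosen H\"older continuous in $p$. By interpolation, the dependence is then H\"older in every $C^k$.

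A chart $(u,s)$ at $p$ is \emph{adapted} if it restricts to such parametrizations on the two axes and has Jacobian $1$ along the $s$-axis. In local Darboux coordinates, a H\"older family of adapted charts is given by
$$(u,s)\mapsto\gamma_p^s(s)+\gamma_p^u(u/j(s))-p,\qquad j(s)=\det\big(\dot\gamma_p^u(0),\dot\gamma_p^s(s)\big).$$
In adapted charts at $p$ and $Fp$, the map $F$ preserves both axes and is linear on them. By area preservation, the $u$-derivative of its first component is constant on the $s$-axis. Thus $F$ has the form
\begin{equation}\label{normal}
(u,s)\mapsto\Big(L_pu\big(1+us\,(a(p)+O(|u|+|s|))\big),\ L_p^{-1}s\big(1+O(|u|)\big)\Big),
\end{equation}
with a H\"older function $a:\Lambda\to\R$.

The coefficient $a$ is additive under composition of maps of the form \eqref{normal}, and every change of adapted chart has this form. So the sum of $a$ over a periodic orbit of $F$ does not depend on the charts. It is the \emph{Birkhoff invariant} of the orbit. A diffeomorphism that commutes with $F$ and reverses the area form changes the sign of this invariant, since it carries adapted charts to adapted charts after the substitution $s\mapsto-s$.

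\begin{lemma}\label{zero}
The point $P_0=(0,0,\sqrt{4+\lambda^2})$ is periodic, and its Birkhoff invariant is zero.
\end{lemma}

\begin{proof}
The involution $\iota(x,y,z)=(x,-y,-z)$ preserves the area form and commutes with $T^3$. Also, $T^3P_0=\iota P_0$. So $\iota T^3$ fixes $P_0$, commutes with the return map $F^3$, and reverses the area form. The invariant therefore equals its own negative.
\end{proof}

Let $m>4$ solve $m^2-3m-4=\lambda^2$, and let $p,q>0$ satisfy $p+q=pq=m$. Then $P_1=(q,p,q)\in S$ is a fixed point of $F$. For small $\lambda$, the next lemma is due to Leclerc \cite{L}.

\begin{lemma}\label{nonzero}
For every $\lambda>0$, the Birkhoff invariant of $P_1$ is nonzero.
\end{lemma}

\begin{proof}
The characteristic polynomial of $DF(P_1)$ on $\R^3$ is $(L-1)(L^2-(2m-1)L+1)$. By Moser's theorem \cite{Mo}, there is an analytic area-preserving chart at $P_1$ in which $F(u,s)=(\beta^2u,\beta^{-2}s)$, where $\beta>1$ is an analytic function of $us$. This chart is adapted. We must show that $\chi=\beta+\beta^{-1}$ has nonzero derivative with respect to $us$ at $0$. At $0$ we have $\chi^2=2m+1=(1+p)(1+q)$.

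Write the $T$-orbit of a point as $(x_{j+1},x_j,x_{j-1})$. The recursion and the equation of $S$ imply
\begin{gather}
x_{j+2}-x_{j-2}=(x_j+1)(x_{j+1}-x_{j-1}),\label{rec1}\\
x_2+x_{-1}=x_0x_1,\qquad x_0^2+x_1^2-x_{-1}x_2=m^2-3m.\label{rec2}
\end{gather}
Put $u=c_1t\zeta$ and $s=c_2t/\zeta$ with constants $c_1,c_2\ne0$. Then $x_j=\sum_kX_k(\beta^j\zeta)^k$ for even $j$ and $x_j=\sum_kY_k(\beta^j\zeta)^k$ for odd $j$. Here $X_k$ and $Y_k$ are $t^{|k|}$ times analytic functions of $t^2$.

To first order, \eqref{rec1} gives $\chi X_{\pm1}=(1+p)Y_{\pm1}$. As the chart is an immersion, the leading terms of $X_{\pm1}$ and $Y_{\pm1}$ are nonzero. We choose $c_1,c_2$ so that $X_{-1}=X_1$, and hence $Y_{-1}=Y_1$, to leading order. Then $\delta=X_1Y_1/\chi$ is a nonzero multiple of $us$ to leading order. The following identities hold up to $O(t^4)$, and the first one up to $O(t^5)$.

The coefficients of $\zeta$ and $\zeta^2$ in \eqref{rec1} give
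\begin{equation}\label{coeff}
\chi X_1(1-Y_2)=Y_1(1+X_0-X_2),\qquad(2m-1)X_2=(1+p)Y_2+\delta,
\end{equation}
and the same equations with $(X,p)$ and $(Y,q)$ interchanged. Therefore
$$X_1^2+Y_1^2=(m+2)\delta,\qquad X_2+Y_2=\frac{5\delta}{2(2m-3)}.$$
Let $U=X_0+Y_0$. The constant terms in \eqref{rec2} give $X_0Y_0=U-(2m+1)\delta$ and
\begin{align*}
m^2-3m&=U^2-3X_0Y_0+2(X_1^2+Y_1^2)-(\chi^3-3\chi)X_1Y_1\\
&=U^2-3U-(4m^2-10m-9)\delta.
\end{align*}
Hence $U=m+(4m^2-10m-9)\delta/(2m-3)$. Finally, multiply the first equation in \eqref{coeff} by its counterpart, cancel $X_1Y_1$, and use the second equation and its counterpart. The result is
$$\chi^2=2U+1-(2m-1)\delta+2(X_2+Y_2)=2m+1+\frac{4\lambda^2}{2m-3}\,\delta.$$
This proves the lemma.
\end{proof}

\begin{prop}\label{fibtwisted}
For every piece $I$ and every $\delta>0$, there is a twisted Cantor system on $I$ whose attractor lies in $\Sigma$ and has dimension larger than $d-\delta$. Its maps satisfy $f_a(\Sigma\cap I)=\Sigma\cap f_a(I)$.
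\end{prop}

\begin{proof}
For a loop $a$, let $f_a:I\to I_a$ be the holonomy from (P1). Our letters are the loops of length $2N$ for which $f_a$ is increasing. They include the concatenations of two loops of length $N$ with the same orientation. So $\sum_a|I_a|^d$ remains bounded below as $N\to\infty$. Distortion is bounded uniformly in $N$, and hence the dimension of the attractor tends to $d$.

Let $A(w)$ be the sum of the function $a(\cdot)$ over $N|w|$ steps of the periodic $F$-orbit with itinerary $w$. By H\"older continuity, it differs by $O(1)$ from the corresponding sum along any orbit in $\Lambda$ that follows $w$. This gives the first two statements of (T1).

By transitivity, for $i=0,1$ there are letters that follow the $T$-orbit of $P_i$ for all but a bounded number of steps. (Traversing a loop twice gives the right orientation.) By Lemmas~\ref{zero} and~\ref{nonzero}, the ratio $A/\tau$ for these letters tends, as $N\to\infty$, to zero if $i=0$ and stays away from zero if $i=1$. Here we take $N$ even, so that both traversals follow the same $F$-orbit. We fix $N$ large, and (T1) follows.

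To prove (T2), let $v,v',h$ be as there, and let $x,\tilde x\in K_v$ have smallest common cylinder $K_{vw}$. We may assume that $w$ is long, since otherwise the estimate follows from bounded distortion. Let $\gamma_v,\gamma_{v'}$ be the arcs belonging to the pieces $f_v(I)$ and $f_{v'}(I)$.

The points $\gamma_v(x)$ and $\gamma_{v'}(h(x))$ lie on the local stable manifold of some $p\in\Lambda\cap R$. In the chart at $p$, they have coordinates $(0,\bar s)$ and $(0,\bar s')$. As $v$ and $v'$ end in different letters, the two arcs lie in disjoint horizontal strips of $R$. Hence $|\bar s-\bar s'|\asymp1$.

Let $(u_k,s_k)$ and $(u_k',s_k')$ be the coordinates of $F^k\gamma_v(\tilde x)$ and $F^k\gamma_{v'}(h(\tilde x))$ in the chart at $F^kp$, for $0\le k\le k_1=N|w|$. Let $L$ be the product of the $k_1$ multipliers along this orbit. Then $|u_0|\asymp|u_0'|\asymp r_w\asymp|L|^{-1}$.

By hyperbolicity, $\sum_{l\le k}|u_l|\le C|u_k|$ and $\sum_k|s_k|\le C$. So \eqref{normal} gives $u_ks_k=u_0s_0(1+O(|u_k|))$, and then
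$$u_{k_1}=Lu_0\exp\big(u_0s_0(A(w)+O(1))\big).$$
The same formula holds for the primed coordinates. The two points lie on one stable leaf, so area preservation gives $|u_{k_1}-u_{k_1}'|\le C|L|^{-1}$, while $|u_{k_1}|\asymp1$. Consequently
$$\log(u_0'/u_0)=(u_0s_0-u_0's_0')A(w)+O(|u_0|).$$
Now $s_0=\bar s+O(|u_0|)$, $s_0'=\bar s'+O(|u_0|)$ and $A(w)=O(\log(1/|u_0|))$. It follows that
\begin{equation}\label{holonomy}
u_0'=u_0+(\bar s-\bar s')A(w)u_0^2+O(u_0^2).
\end{equation}
By (P1), there are numbers $\kappa,\kappa'$ of modulus $\asymp1$, independent of $\tilde x$, with
$$u_0=\kappa\,\frac{\tilde x-x}{r_v}+O(u_0^2),\qquad u_0'=\kappa'\,\frac{h(\tilde x)-h(x)}{r_{v'}}+O(u_0^2).$$
Inserting these in \eqref{holonomy}, we obtain the estimate in (T2) with $\sigma(x)=\kappa(\bar s-\bar s')/r_v$. The sign of $\sigma(x)$ records on which side of the oriented arc $\gamma_v$ the disjoint arc $\gamma_{v'}$ lies, so it does not depend on $x$.
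\end{proof}

\section{The Spectrum in Two Dimensions}\label{Spectrum}

Before proving Theorem~\ref{main}, we deal with the critical case. We write $\Sigma_i=\Sigma_{\lambda_i}$ and $d_i=d(\lambda_i)$.

\begin{prop}\label{critical}
If $d_1+d_2\le1$, then $\Leb(\Sigma_1+\Sigma_2)=0$.
\end{prop}

\begin{proof}
If $d_1+d_2<1$, this follows from (P2) by covering. So let $d_1+d_2=1$. Let $\nu$ be the product of the Hausdorff measures on $\Sigma_1$ and $\Sigma_2$, and put $\pi(x_1,x_2)=x_1+x_2$. Balls of radius $r\le1$ centered in $\Sigma_1\times\Sigma_2$ have $\nu$-measure $\asymp r$.

We claim that for each $\delta>0$ there is $c>0$ such that every such ball contains a compact set $X\subset\Sigma_1\times\Sigma_2$ with
\begin{equation}\label{thin}
\nu(X)\ge cr,\qquad\Leb(\pi X)\le\delta\nu(X).
\end{equation}
Take twisted systems on pieces $I_i$ from Proposition~\ref{fibtwisted}, and put $B_i=\Sigma_i\cap I_i$. Fix letters $a_i$, and let $\xi_i$ be the fixed point of $f_{a_i}$. Let $g$ range over the holonomies from $I_i$ to other pieces, composed with arbitrary maps $f_w$. By bounded distortion, the maps
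$$\frac{g\circ f_{a_i}^k-g(\xi_i)}{(g\circ f_{a_i}^k)'(\xi_i)}$$
converge as $k\to\infty$, uniformly in $g$, to a $C^1$ embedding $\Phi_i$ that does not depend on $g$.

The set $\Phi_1(B_1)\times\Phi_2(B_2)$ has finite length and two null projections, so it is purely unrectifiable. By Besicovitch's projection theorem \cite[Chapter~18]{Ma}, there is $s>0$ such that both sets $\Phi_1(B_1)\pm s\Phi_2(B_2)$ are null. Small neighborhoods of a compact null set have small measure. Hence there are $k$ and an open interval $U\subset(0,\infty)$ such that
$$X=g_1f_{a_1}^k(B_1)\times g_2f_{a_2}^k(B_2)$$
satisfies $\Leb(\pi X)\le\delta\nu(X)$ whenever $|g_2'(\xi_2)/g_1'(\xi_1)|\in U$.

By (P2), our ball contains a product of two pieces of length $\asymp r$. Let $g_1,g_2$ be the holonomies onto them. If we replace $g_i$ by $g_i\circ f_{w_i}^{l_i}$, then $\log|g_2'(\xi_2)/g_1'(\xi_1)|$ becomes
$$l_1\tau(w_1)-l_2\tau(w_2)+\mathrm{const}+o(1),\qquad l_1,l_2\to\infty.$$
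The constant is bounded and the error is small, uniformly in the ball. By Lemma~\ref{dense}, we can bring the ratio into $U$ with fixed words $w_i$ and bounded exponents $l_i$. This proves \eqref{thin}.

Suppose now that $\Sigma_1+\Sigma_2$ has positive measure. The lower density of $\pi_*\nu$ is positive at each of its points, so $\pi_*\nu$ has a nonzero absolutely continuous part. Thus there is a set $Y$ with $\nu(Y)>0$ and $\pi_*(\nu|_Y)\le C\Leb$. For $\delta=1/(2C)$, every set $X$ as in \eqref{thin} has $\nu(X\setminus Y)\ge\nu(X)/2\ge cr/2$. So $Y$ has no density point with respect to $\nu$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Clearly (iv) $\Longrightarrow$ (iii) $\Longrightarrow$ (ii), and (ii) $\Longrightarrow$ (i) is Proposition~\ref{critical}.

Assume (i), and let $E_i\in\Sigma_i$. By (P2) and Proposition~\ref{fibtwisted}, arbitrarily small neighborhoods of $E_1$ and $E_2$ contain twisted attractors $K_i\subset\Sigma_i$ whose dimensions add up to more than one. By Theorem~\ref{sum}, $K_1+K_2$ contains an interval. So $E_1+E_2$ lies in the closure of the interior of $\Sigma_1+\Sigma_2$. This is (iv).

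Finally, $\Sigma_1+\Sigma_2$ is compact and has no isolated points. If it has measure zero, it is therefore a Cantor set.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $N_\lambda$ be the one-dimensional density of states measure. By \cite{DGY}, it is exact-dimensional, $\dim N_\lambda<d(\lambda)$, and both dimensions are continuous in $\lambda$. Moreover, $d(\lambda)\to1$ as $\lambda\to0$ \cite{DG11}, and $d(\lambda)\to0$ as $\lambda\to\infty$ \cite{DEGT}.

For $\lambda$ slightly below the least solution of $d(\lambda)=1/2$, we thus have $\dim N_\lambda<1/2<d(\lambda)$. The first assertion then follows from Theorem~\ref{main}. The measure $N_\lambda*N_\lambda$ is carried by a set of dimension less than one. It is the average over $(\omega_1,\omega_2)$ of the spectral measure of \eqref{square} at any lattice site, so these spectral measures are almost surely singular. They are continuous, because they are convolutions of one-dimensional spectral measures, and the latter have no atoms \cite{DL99}.
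\end{proof}

\end{document}
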